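\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\Ci{C^\infty}
\def\f{\varphi}
\def\C{\mathcal C}
\def\J{\mathcal J}
\def\P{\mathcal P}
\def\Y{\mathcal Y}
\def\dist{\operatorname{dist}}
\def\Hess{\operatorname{Hess}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\Id{\operatorname{Id}}

\begin{document}

\title[Marked length spectrum rigidity in dimension three]
{Marked length spectrum rigidity in dimension three: smooth conjugacies and total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed negatively curved three-manifold is determined up to
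isometry by its marked length spectrum. This is the three-dimensional case of
the conjecture of Burns and Katok. Using polynomial normal forms for contractions,
we first show that, in every dimension, a continuous time-preserving conjugacy
between contact Anosov flows is $\Ci$. In particular, the marked length spectrum
of a negatively curved manifold of any dimension determines its volume.
The isometry is then obtained from a sharp bound on the total curvature of wave
fronts in three-dimensional Hadamard manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Sternberg \cite{St} showed that a smooth contraction is polynomial in suitable
coordinates. The non-stationary version of this result, developed by Guysinsky and
Katok \cite{GK} and by Kalinin and Sadovskaya \cite{KS}, gives such coordinates on
the leaves of a contracting foliation. Their main purpose is rigidity. One wants to
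prove that a continuous conjugacy between two hyperbolic systems is smooth, and
then that it preserves the geometry from which the systems came. For geodesic
flows this is the content of the following problem from 1985.
\vskip.2cm

\noindent {\bf Conjecture of Burns and Katok \cite{BK}.}
{\it Two closed Riemannian manifolds of negative sectional curvature with the same
marked length spectrum are isometric.}
\vskip.2cm

Otal \cite{O} and Croke \cite{C} proved the conjecture for surfaces, and Guillarmou,
Lefeuvre and Paternain \cite{GLP} extended their result to surfaces with Anosov
geodesic flow. In higher dimensions it is known when the two metrics are conformal
(Katok \cite{Ka}), when one of them is locally symmetric (Hamenst\"adt \cite{H2},
using the theorem of Besson, Courtois and Gallot \cite{BCG}), and when they are
close in a $C^N$ topology with $N$ large (Guillarmou and Lefeuvre \cite{GL}).
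To our knowledge it was open in every dimension greater than two.

Equality of marked length spectra gives a continuous conjugacy of the geodesic
flows, and two difficulties remain. The first is the regularity of this conjugacy.
Feldman and Ornstein \cite{FO} showed that it is $C^1$ for surfaces. Gogolev and
Rodriguez Hertz \cite{GRH} obtained differentiability for higher-dimensional
contact Anosov flows whose invariant distributions are $C^1$, as happens in strictly
$1/4$-pinched curvature, and $\Ci$ regularity under further pinching. In general
the distributions are only H\"older continuous. Even the equality of volumes,
proved in \cite{H2}, was subject to a $C^1$ assumption on the distributions.
The second difficulty is that a smooth conjugacy has no evident reason to send
unit tangent spheres to unit tangent spheres. Croke and Kleiner \cite{CK} overcame
it for manifolds with a parallel vector field, a class which excludes negative
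curvature.

We resolve the first difficulty in all dimensions and the second in dimension
three. This proves the conjecture for three-manifolds, with no assumption of
pinching, genericity or closeness.

For smoothness we use the temporal distance function, which is preserved by the
conjugacy, as in \cite{FO,GRH}. It need not be differentiable. However, near a
periodic orbit a normal form approximates it to high order by a fixed
finite-dimensional space of smooth functions of the jets of unstable leaves.
Approximations of this kind appear in the templates of Tsujii and Zhang \cite{TZ}
and in the factorization method \cite{BEFR}. The new point is that Sard's theorem
allows us to differentiate the resulting identity in the space of jets, and that for
contact flows the derivative is a smooth function on an unstable leaf.

The passage to an isometry follows the scheme of Croke's proof for surfaces, in which
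Jensen's inequality along the flow is played against the Gauss--Bonnet theorem on a
caustic. In dimension three the caustic has two sheets. We work on a surface lying
between them, which is selected by the topology of level sets of distance functions.
The selection rule comes from the pairing of critical points in persistent homology
\cite{ELZ}. The use of the Gauss--Bonnet theorem to control total curvature in
dimension three is familiar from Kleiner's isoperimetric theorem \cite{Kle}.

\section{Definitions and Results}

All manifolds carrying metrics or flows in this section are closed and connected, and
all metrics, forms and flows are $\Ci$. For a Riemannian manifold $(M,g)$ we denote
by $SM$ its unit tangent bundle and by $\gamma_v$ the geodesic with initial vector
$v$. If $g$ has negative curvature, every nontrivial conjugacy class $c$ of $\pi_1(M)$
contains a unique closed geodesic, whose length we denote by $\ell_g(c)$.

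\begin{definition}
Negatively curved manifolds $(M_1,g_1)$ and $(M_2,g_2)$ have {\em the same marked
length spectrum} if there is an isomorphism $\iota:\pi_1(M_1)\to\pi_1(M_2)$ such
that $\ell_{g_2}(\iota c)=\ell_{g_1}(c)$ for all $c$.
A {\em conjugacy} between flows $\f_1^t$ and $\f_2^t$ is a homeomorphism $h$ such
that $h\circ\f_1^t=\f_2^t\circ h$ for all $t\in\R$.
\end{definition}

If the marked length spectra are the same, then there is a conjugacy $SM_1\to SM_2$
of the geodesic flows which lifts to an $\iota$-equivariant map of the unit tangent
bundles of the universal covers \cite{H1}. Our main theorem describes all conjugacies
in dimension three. Only one of the two metrics needs to be negatively curved.

\begin{theorem}\label{Main}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be closed Riemannian three-manifolds with geodesic
flows $\f_1^t$ and $\f_2^t$. Suppose that $\f_1^t$ is Anosov and that $g_2$ has
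negative sectional curvature. Then every conjugacy $h:SM_1\to SM_2$ has the form
$$h=\f_2^{t_0}\circ D\psi,$$
where $t_0\in\R$ and $\psi:M_1\to M_2$ is an isometry.
\end{theorem}

Applying this to the conjugacy from \cite{H1} we obtain the conjecture in dimension
three.

\begin{corollary}
Closed negatively curved three-manifolds with the same marked length spectrum are
isometric, by an isometry which induces the marking $\iota$.
\end{corollary}

A {\em contact Anosov flow} is an Anosov flow which is the Reeb flow of a contact form
$\alpha$. An Anosov geodesic flow is an example, with $\alpha$ the Liouville form.
The next theorem is the first step in the proof of Theorem \ref{Main}. It holds in all
dimensions and requires no bunching.

\begin{theorem}\label{Smooth}
Let $\f_1^t$ and $\f_2^t$ be contact Anosov flows on closed manifolds $N_1$ and $N_2$,
with contact forms $\alpha_1$ and $\alpha_2$. Then every conjugacy $h:N_1\to N_2$
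is a $\Ci$ diffeomorphism, and $h^*\alpha_2=\alpha_1$.
\end{theorem}

The contact volume of $SM$ is a dimensional constant times the volume of $M$. Hence
we obtain the following.

\begin{corollary}
Closed negatively curved manifolds of any dimension with the same marked length
spectrum have $\Ci$ conjugate geodesic flows and equal volumes.
\end{corollary}

\begin{remark}
We do not prove the conjecture of Burns and Katok in dimensions greater than three.
The restriction comes from Lemma \ref{basis} and Proposition \ref{total}.
\end{remark}

\section{Proof of Theorem \ref{Smooth}}

The manifolds $N_1$ and $N_2$ have the same dimension $2d+1$. We denote by $W^s$ and
$W^u$ the strong stable and unstable foliations, and recall some standard facts.
The leaves are Legendrian, and local leaves depend continuously on the point in the
$\Ci$ topology. The flows preserve volume, so they are transitive. The maps $h$ and
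$h^{-1}$ send strong leaves to strong leaves and are uniformly continuous with respect
to distances in the leaves.

We choose Riemannian metrics and $0<\lambda<\chi$ so that, for both flows and all
$t\ge0$, the restrictions of $\f^{-t}$ and $\f^t$ to unstable leaves are
$e^{-\lambda t}$-Lipschitz and $e^{\chi t}$-Lipschitz respectively. Distances between
points of one leaf are measured in that leaf. For a small $\e>0$ and $y\in N_1$ we put
$$B_t(y)=\f_1^{-t}\big(W^u_\e(\f_1^ty)\big),$$
where $W^u_\e(x)$ is the ball of radius $\e$ in $W^u(x)$.

We will first approximate $h$ by a smooth map at one point of one unstable leaf, and
then spread this regularity by the dynamics. We use the following form of the normal
form theorem. It holds because the contraction can be made a sub-resonance polynomial,
and such polynomials form a group; see also \cite{KS}.
\vskip.2cm

\noindent {\bf Normal Form Theorem \cite{St,GK}.}
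{\it Let $F$ be a germ of a $\Ci$ diffeomorphism of $\R^m$ fixing $0$, such that all
eigenvalues of $D_0F$ have modulus less than one. Then there are $\Ci$ coordinates
near $0$ in which the iterates $F^n$, $n\ge1$, are polynomials of uniformly bounded
degree.}

\subsection{Temporal distance near a periodic orbit}\label{temporal}

In this subsection we consider one contact Anosov flow. Let $p$ be a periodic point
and let $f=\f^T$, where $T$ is a multiple of its period. By the Darboux theorem for a
pair of transverse Lagrangian submanifolds, applied in a section transverse to the
flow, there are coordinates $(q,z,s)\in\R^d\times\R\times\R^d$ centered at $p$ such that
$$\alpha=dz-s\cdot dq,\qquad W^u_{loc}(p)=\{z=0,\ s=0\},\qquad
W^s_{loc}(p)=\{q=0,\ z=0\}.$$
The flow is the translation in $z$. Hence $f$ projects to a symplectic map of the
$(q,s)$-space which preserves both coordinate subspaces. We take $T$ large and then
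$\rho>0$ small, so that on the box $|q|,|s|\le\rho$ this map is $C^1$-close to its
linear part, at least doubles $|q|$, and at least halves $|s|$.

Let $\C$ be the convex set of $\Ci$ functions $\theta$ on $\{|q|\le\rho\}$ with
$\theta(0)=0$, $|\nabla\theta|\le\rho$ and $\|D^2\theta\|\le1/2$. Each $\theta\in\C$
defines a Legendrian disc
$$L_\theta=\{(q,\theta(q),\nabla\theta(q)):\ |q|\le\rho\},$$
which meets $W^s_{loc}(p)$ at $s=\nabla\theta(0)$. The part of $f(L_\theta)$ over
$\{|q|\le\rho\}$ is a disc of the same kind, which we denote by $L_{f_*\theta}$. This is
the usual graph transform, and for each $j$ the iterates of a $C^j$-bounded subset of
$\C$ remain bounded in $C^j$ \cite{HPS}. The local unstable leaf of a point
$s\in W^s_{loc}(p)$ close to $p$ is $L_{\theta_s}$ for some $\theta_s\in\C$, and
$\theta_p=0$.

Let $O$ be a small neighborhood of $p$. The local stable leaf of a point of $O$ is
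Legendrian, so it has the form
$$W=\{(\nabla\Theta(s),\ s\cdot\nabla\Theta(s)-\Theta(s),\ s):\ |s|\le\rho\}.$$
Here $|\nabla\Theta|\le\rho/2$, $\|D^2\Theta\|\le1/2$, and the functions $\Theta$ are
uniformly bounded in every $C^j$. We write $|W|=\sup|\nabla\Theta|$.

For $\theta\in\C$ the equations $q=\nabla\Theta(s)$, $s=\nabla\theta(q)$ have a unique
solution, by the contraction principle. We denote its first component by
$q(\theta,W)$ and note that $|q(\theta,W)|\le|W|$. The {\em temporal distance}
$\Delta(\theta,W)$ is the small number $t$ for which $\f^t(W)$ meets $L_\theta$. Thus
$$\Delta(\theta,W)=\theta(q)-s\cdot q+\Theta(s),$$
evaluated at this solution. The solution is a critical point of the right side as a
function of $(q,s)$. Therefore the derivative of $\Delta$ with respect to $\theta$, in
the direction of a function $\xi$, is
\begin{equation}\label{envelope}
D_\theta\Delta(\theta,W)\,\xi=\xi\big(q(\theta,W)\big).
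\end{equation}
This formula is the essential use of the contact form. It shows, together with the
fixed point equation for $q$, that if $\theta,\tilde\theta\in\C$ have the same $k$-jet
at $0$, then
\begin{equation}\label{jet}
|\Delta(\theta,W)-\Delta(\tilde\theta,W)|\le C|W|^{k+1},\qquad
|q(\theta,W)-q(\tilde\theta,W)|\le C|W|^{k}.
\end{equation}
The constant depends only on the $C^{k+1}$ norms of $\theta$ and $\tilde\theta$.

We say that $W$ has {\em depth} $n$ if it is the local stable leaf of a point $x$ with
$f^jx\in O$ for $0\le j\le n$. Let $W_j$ be the local stable leaf of $f^jx$. Then
$f(W_j)\subset W_{j+1}$. Since $f$ doubles $|q|$ and commutes with the flow,
\begin{equation}\label{depth}
|W_j|\le2^{j-n}\rho\quad\text{and}\quad
\Delta(f_*^j\theta,W_j)=\Delta(\theta,W)\qquad\text{for }0\le j\le n.
\end{equation}

We fix $k\ge2$ and denote by $\Y$ the space of polynomials on $\R^d$ of degree at
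most $k$ which vanish at $0$. Small elements of $\Y$ belong to $\C$.

\begin{lemma}\label{finite}
There are a compact neighborhood $\Y_0$ of $\,0$ in $\Y$, a finite-dimensional space
$\P$ of $\,\Ci$ functions on $\Y_0$, and a constant $C$ with the following property.
For every $n$ and every $W$ of depth $n$ there is $P\in\P$ such that
$$\|\Delta(\,\cdot\,,W)-P\|_{C^1(\Y_0)}\le C\,2^{-kn/4}.$$
\end{lemma}

\begin{proof}
Since $f$ preserves $W^s_{loc}(p)$, the $k$-jet of $f_*\theta$ at $0$ is a smooth
function of the $k$-jet of $\theta$. This defines a local diffeomorphism $\hat f$ of
$\Y$ fixing $0$. Its derivative at $0$ sends $\xi$ to the $k$-jet of
$\xi\circ(f|_{W^u(p)})^{-1}$, as one sees by differentiating the identity in
\eqref{depth} and using \eqref{envelope}. The eigenvalues of this derivative are
products of eigenvalues of $Df^{-1}|_{E^u(p)}$, so they have modulus less than one.

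We use the coordinates given by the Normal Form Theorem, in which all $\hat f^m$ have
degree at most some $D$. Let $\Y_0$ be a small closed ball in these coordinates, for a
Euclidean norm in which $\hat f$ contracts by a factor $\beta<1$.

Let $m=\lfloor n/2\rfloor$. For $\theta\in\Y_0$ the functions $f_*^m\theta$ and
$\hat f^m\theta$ have the same $k$-jet and bounded $C^{k+1}$ norms. By \eqref{jet} and
\eqref{depth},
$$\Delta(\theta,W)=\Delta(\hat f^m\theta,W_m)+O(2^{-kn/2}).$$
The functions $\Delta(\,\cdot\,,W_m)$ are uniformly bounded in every $C^j(\Y_0)$. We fix
$j$ with $\beta^j\le2^{-k}$ and replace $\Delta(\,\cdot\,,W_m)$ by its Taylor polynomial
of degree $j$ at $0$. On $\hat f^m(\Y_0)$ the error is $O(\beta^{jm})=O(2^{-kn/2})$.
Hence $\Delta(\,\cdot\,,W)$ is uniformly within $O(2^{-kn/2})$ of an element $P$ of the
space $\P$ of polynomials of degree at most $jD$.

The sup norm of $P$ is bounded and $\P$ is finite-dimensional, so the $C^2$ norm of
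$P$ is bounded. The same holds for $\Delta(\,\cdot\,,W)$. The inequality
$\|\cdot\|_{C^1}\le C\|\cdot\|_{C^0}^{1/2}\|\cdot\|_{C^2}^{1/2}$ completes the proof.
\end{proof}

\subsection{Approximation of the conjugacy at one point}

The next lemma allows us to differentiate an approximate identity which holds only
along the image of a continuous map.

\begin{lemma}\label{sard}
Let $U\subset\R^m$ be open, let $\mathcal V$ be a finite-dimensional space of $\,\Ci$
functions on $U$, and let $\pi:U\to\R^d$ be $\Ci$. Let $S$ be an open ball in $\R^d$
and let $\sigma:S\to U$ be a continuous map with relatively compact image in $U$, such
that $\pi\circ\sigma$ is an open map. Then there are $y\in S$, vectors
$\xi_1,\dots,\xi_d\in\R^m$, and a constant $C$ such that the vectors
$D_{\sigma(y)}\pi\,\xi_j$ form the standard basis of $\,\R^d$ and
$$|D_{\sigma(y)}R\,\xi_j|\le C\sup_S|R\circ\sigma|\qquad
\text{for all }R\in\mathcal V\text{ and all }j.$$
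\end{lemma}

\begin{proof}
Let $\mathcal V_0=\{R\in\mathcal V:\ R\circ\sigma\equiv0\}$. We choose $y_0\in S$ at
which the dimension $l$ of $\{D_{\sigma(y_0)}R:\ R\in\mathcal V_0\}$ is maximal, and
take $R_1,\dots,R_l\in\mathcal V_0$ with independent differentials at $\sigma(y_0)$.
Near this point their common zero set is a smooth submanifold $Z$. It contains
$\sigma(S')$ for a small neighborhood $S'$ of $y_0$. By maximality of $l$, for every
$y\in S'$ the differentials of all elements of $\mathcal V_0$ vanish on
$T_{\sigma(y)}Z$.

The set $\pi(\sigma(S'))$ is open, so by Sard's theorem it contains a regular value of
$\pi|_Z$. Hence there are $y\in S'$ and $\xi_j\in T_{\sigma(y)}Z$ which project to the
standard basis. The functional $R\mapsto D_{\sigma(y)}R\,\xi_j$ descends to the
finite-dimensional space $\mathcal V/\mathcal V_0$, on which $\sup_S|R\circ\sigma|$ is a
norm. This gives the estimate.
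\end{proof}

\begin{proposition}\label{point}
There are a point $y\in N_1$ and a $\Ci$ map $g$ from a neighborhood of $y$ in $W^u(y)$
to $W^u(hy)$ such that
\begin{equation}\label{approx}
e^{\chi t}\sup_{u\in B_t(y)}\dist(gu,hu)\to0\quad\text{as }t\to\infty.
\end{equation}
\end{proposition}

\begin{proof}
We apply Section \ref{temporal} to $\f_1$ at a periodic point $p_1$ and to $\f_2$ at
$p_2=h(p_1)$, with the same $T$. The objects for the two flows are distinguished by the
indices $1$ and $2$. We fix $k\ge 2$ such that $2^{k/4}>e^{\chi T}$.

For $s\in W^s_{loc}(p_i)$ let $\sigma_i(s)\in\Y$ be the $k$-jet of $\theta_s$. Let $S$
be a small ball around $p_1$ in $W^s(p_1)$, so that
$$\sigma(s)=\big(\sigma_1(s),\sigma_2(hs)\big)$$
takes values in a compact subset of the interior of $\Y_{0,1}\times\Y_{0,2}$. We apply
Lemma \ref{sard} to $\sigma$, to the space of functions
$R(\theta^1,\theta^2)=P_1(\theta^1)-P_2(\theta^2)$ with $P_i\in\P_i$, and to
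$\pi(\theta^1,\theta^2)=\nabla\theta^2(0)$. The map $\pi\circ\sigma$ is $h|_S$ written in
coordinates, so it is open. We obtain a point $y\in S$ and vectors
$\xi_j=(\xi^1_j,\xi^2_j)\in\Y\times\Y$. The polynomial maps
$$\Xi_i=(\xi^i_1,\dots,\xi^i_d):\ \R^d\to\R^d$$
satisfy $\Xi_i(0)=0$ and $D_0\Xi_2=\Id$.

Let $u\in B_{nT}(y)$, and let $W$ and $W'$ be the local stable leaves of $u$ and $hu$.
If $S$ and $\e$ are small, both have depth $n$. Since $h$ commutes with the flows and
preserves the strong foliations, it preserves temporal distances:
$$\Delta_1(\theta_s,W)=\Delta_2(\theta_{hs},W')\qquad\text{for all }s\in S.$$
Let $P_1$ and $P_2$ approximate $\Delta_1(\,\cdot\,,W)$ and $\Delta_2(\,\cdot\,,W')$ as in
Lemma \ref{finite}, and let $R=P_1-P_2$. The last identity, \eqref{jet} and \eqref{depth}
give $\sup_S|R\circ\sigma|=O(2^{-kn/4})$. Lemma \ref{sard} then gives
$D_{\sigma(y)}R\,\xi_j=O(2^{-kn/4})$. Since the approximations hold in $C^1$, formula
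\eqref{envelope} turns this into
$$\Xi_1\big(q(\sigma_1(y),W)\big)=\Xi_2\big(q(\sigma_2(hy),W')\big)+O(2^{-kn/4}).$$
By \eqref{jet} we may replace here $\sigma_1(y)$ by $\theta_y$ and $\sigma_2(hy)$ by
$\theta_{hy}$. But $u$ lies on both $L_{\theta_y}$ and $W$, so $q(\theta_y,W)$ is the
$q$-coordinate $q(u)$ of $u$. The same applies to $hu$. Thus
$$\Xi_1(q(u))=\Xi_2(q(hu))+O(2^{-kn/4})\qquad\text{for all }u\in B_{nT}(y),$$
with a constant independent of $u$ and $n$. The function $q$ is a smooth coordinate
system on each of the two local unstable leaves, and $\Xi_2$ is invertible near $0$.
The map $g$ given in these coordinates by $\Xi_2^{-1}\circ\Xi_1$ satisfies \eqref{approx}
by the choice of $k$.
\end{proof}

\subsection{Smoothness along the leaves}

The following lemma is a variant of de la Llave's observation \cite{L} that a conjugacy
of sufficiently high finite regularity is $\Ci$.

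\begin{lemma}\label{spread}
Let $y\in N_1$, and let $g$ be a $\Ci$ map from a neighborhood of $y$ in $W^u(y)$ to
$W^u(hy)$ which satisfies \eqref{approx}. Then for every $x$ in the $\omega$-limit set of
$y$ the restriction of $h$ to $W^u_\e(x)$ is $\Ci$, and its derivatives of each order are
bounded uniformly in $x$.
\end{lemma}

\begin{proof}
For large $t$ the map $g_t=\f_2^t\circ g\circ\f_1^{-t}$ is defined on
$W^u_\e(\f_1^ty)$. By \eqref{approx}, its uniform distance to $h$ tends to zero. We write
these maps in uniformly smooth charts of the leaves. We fix an integer $r>\chi/\lambda$
and show that $A(t)=\sup\|D^rg_t\|$ is bounded.

Let $0<\eta<1$. Since $h$ is uniformly continuous, there is $0<\delta<\e/4$ such that,
for all large $t$, the oscillation of $g_t$ on each ball of radius $\delta$ is at most
$\eta$. The interpolation inequality on such balls gives
\begin{equation}\label{interp}
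\|D^jg_t\|\le C\eta^{1-j/r}\big(A(t)+\eta\,\delta^{-r}\big)^{j/r}
\quad\text{on }W^u_{\e/2}(\f_1^ty),\qquad1\le j\le r.
\end{equation}

Now we differentiate $g_{t+b}=\f_2^b\circ g_t\circ\f_1^{-b}$ a total of $r$ times. For
large $b$ only points of $W^u_{\e/2}(\f_1^ty)$ are involved. The term containing
$D^rg_t$ has norm at most $Ce^{(\chi-\lambda r)b}A(t)$, where $C$ does not depend on $b$.
Every other term is bounded by a constant $C_b$ times a product
$\|D^{j_1}g_t\|\cdots\|D^{j_l}g_t\|$ with all $j_i<r$ and $\sum j_i\le r$. By
\eqref{interp}, such a product is at most $C\eta^{1/r}(1+A(t)+\delta^{-r})$. Hence
$$A(t+b)\le\big(Ce^{(\chi-\lambda r)b}+C_b\,\eta^{1/r}\big)A(t)+C_{b,\eta}$$
for all large $t$. We choose $b$, and then $\eta$, so that the coefficient of $A(t)$ is at
most $1/2$. It follows that $A(t)$ is bounded as $t\to\infty$, and hence so are the $C^r$
norms of $g_t$.

If $\f_1^{t_j}y\to x$, then the discs $W^u_\e(\f_1^{t_j}y)$ converge to $W^u_\e(x)$ in the
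$\Ci$ topology, and $g_{t_j}$ converge uniformly to $h$. Thus $h$ is $C^{r-1}$ on
$W^u_\e(x)$ with uniform bounds. Since $r$ can be arbitrarily large, the lemma follows.
\end{proof}

By Proposition \ref{point} and Lemma \ref{spread}, $h$ is $\Ci$ on some unstable disc.
The points with dense forward orbit form a dense set saturated by weak stable leaves, so
this disc contains such a point $y'$. We apply Lemma \ref{spread} again, at $y'$ and
with $g=h$. It shows that $h$ is $\Ci$ along all unstable leaves with uniform bounds.
By interpolation, its derivatives along these leaves are continuous on $N_1$. The same
holds along weak unstable leaves, because $h$ commutes with the flows, and along stable
leaves, by reversing time.
\vskip.2cm

\noindent {\bf Journ\'e's Lemma \cite{J}.}
{\it Consider two transverse continuous foliations of complementary dimensions with
uniformly $\Ci$ leaves. A function which is uniformly $\Ci$ along the leaves of both
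is $\Ci$.}
\vskip.2cm

We conclude that $h$ is $\Ci$, and by symmetry so is $h^{-1}$. The forms $h^*\alpha_2$
and $\alpha_1$ both vanish on $E^s\oplus E^u$ and equal one on the generator of the
flow, so they coincide. This proves Theorem \ref{Smooth}. \hfill$\square$

\section{Proof of Theorem \ref{Main}}

By Theorem \ref{Smooth}, $h$ maps each unit tangent sphere of $M_1$ to a smooth
Legendrian sphere in $SM_2$. We define a total curvature of such a sphere and prove
that it is at most $4\pi$. We then use the flow to show that its average is at least
$4\pi$, and examine the case of equality.

\subsection{Focal times}

Let $M$ be a closed Riemannian three-manifold with Anosov geodesic flow. For $v\in SM$
let $\J_v$ be the space of Jacobi fields along $\gamma_v$ orthogonal to $\gamma_v'$.
They satisfy $J''=-RJ$, where $R=R(t)$ is the Jacobi operator. As usual we identify
$\J_v$ with the contact plane at $v$. The derivative of the flow then acts by the shift
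of time, and $d\alpha$ becomes the form
$$\omega(J,I)=\langle J',I\rangle-\langle J,I'\rangle,$$
which can be evaluated at any time. Every $J\in\J_v$ is the sum of an unstable field
$J^u$ and a stable field $J^s$. They satisfy $(J^u)'=U^+J^u$ and $(J^s)'=-U^-J^s$, where
$U^\pm(t)$ are symmetric and $U^++U^-$ is positive definite \cite{E,Kli}. In negative
curvature both $U^+$ and $U^-$ are positive definite. We consider the quadratic form
$$Q(J)=\omega(J^u,J^s)=\langle(U^++U^-)J^u,J^s\rangle.$$

\begin{definition}
A Lagrangian plane $\Lambda\subset\J_v$ is {\em admissible} if $Q$ is negative definite
on $\Lambda$.
\end{definition}

This is an open condition. The {\em vertical} plane $\{J:\ J(0)=0\}$ is admissible,
since its elements satisfy $J^s(0)=-J^u(0)$.

Suppose now that the curvature is negative and that $\Lambda$ is admissible. If $J\ne0$
and $J'(t)=0$, then $w=U^+J^u=U^-J^s$ is nonzero at time $t$, and
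$$Q(J)=\langle w,(U^-)^{-1}w\rangle+\langle(U^+)^{-1}w,w\rangle>0.$$
Therefore $J\mapsto J'(t)$ is an isomorphism from $\Lambda$ to $\gamma_v'(t)^\perp$ for
every $t$. We define $r(t)$ by
$$J(t)=r(t)J'(t),\qquad J\in\Lambda.$$
The operator $r(t)$ is symmetric, because $\Lambda$ is Lagrangian, and the Jacobi equation
gives
\begin{equation}\label{riccati}
r'=\Id+rRr.
\end{equation}

The quadratic form $\langle J(t),J'(t)\rangle=\langle rJ',J'\rangle$ on $\Lambda$ is
strictly increasing in $t$, as its derivative is $|J'|^2-\langle RJ,J\rangle$. Since
$\Lambda$ contains no nonzero stable or unstable fields, this form is positive definite
for large $t$ and negative definite for large $-t$. Hence $r(t)$ is singular at exactly
two times $t_1\le t_2$, counted with multiplicity. We call them the {\em focal times} of
$\Lambda$. They depend continuously on $\Lambda$. The operator $r(t)$ is negative definite
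for $t<t_1$, indefinite for $t_1<t<t_2$, and positive definite for $t>t_2$.

A {\em focal basis} of $\Lambda$ consists of fields $J_1,J_2$ with $J_i(t_i)=0$ and
$|J_i'(t_i)|=1$. If $t_1=t_2$, we also require that $J_1'(t_1)$ and $J_2'(t_1)$ be
orthogonal. We define area densities on $\Lambda$ by
$$\kappa_t(J,I)=|J'(t)\wedge I'(t)|\qquad\text{and}\qquad
\kappa_*=\min_{t_1\le t\le t_2}\kappa_t.$$
The density $\kappa_*$ depends continuously on $\Lambda$.

\begin{lemma}\label{basis}
For a focal basis we have $\kappa_*(J_1,J_2)\ge1$, with equality only if $t_1=t_2$.
\end{lemma}

\begin{proof}
If $t_1=t_2$ the value is $1$. Suppose that $t_1<t<t_2$. The matrix with entries
$\langle J_i',J_j\rangle$ is symmetric, and its diagonal entries $|J_i|\,|J_i|'$ have
opposite signs. The absolute value of its determinant is
$|J_1'\wedge J_2'|\,|J_1\wedge J_2|$. Hence
$$|J_1'\wedge J_2'|\cdot|J_1|\,|J_2|\ \ge\ |J_1'\wedge J_2'|\,|J_1\wedge J_2|\ \ge\
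|J_1|\,|J_2|\cdot\big||J_1|'\big|\,\big||J_2|'\big|.$$
In negative curvature $|J_i|$ is strictly convex away from its zero. So $|J_1|'$ strictly
increases from $1$ on $[t_1,t_2]$, and $|J_2|'$ strictly increases to $-1$. The product of
their absolute values is therefore greater than $1$ on the whole closed interval, and so is
$\kappa_t(J_1,J_2)$.
\end{proof}

\subsection{Total curvature of wave fronts}

Let $X$ be the universal cover of a closed negatively curved three-manifold. Let
$L\subset SX$ be a smooth Legendrian two-sphere with admissible tangent planes. Then
$t_1$ and $t_2$ are continuous functions on $L$, and $\kappa_t$ and $\kappa_*$ are area
densities on $L$. Where the wave front $v\mapsto\gamma_v(t)$ is immersed, its shape
operator is $r(t)^{-1}$ and $\kappa_t$ is its absolute Gauss--Kronecker curvature times its
area element.

\begin{proposition}\label{total}
For every such sphere $L$ we have $\int_L\kappa_*\le4\pi$.
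\end{proposition}

\begin{proof}
We will find a measurable function $\tau$ on $L$ with $t_1\le\tau\le t_2$ such that
$\int_L\kappa_\tau\le4\pi$.
\vskip.1cm

{\it Step 1. Distance functions.}
For $T>\max t_2$ the map $y(v)=\gamma_v(T)$ is an immersion of $L$ with positive definite
shape operator. A closed immersed surface with this property in a three-dimensional
Hadamard manifold is embedded and bounds a convex domain \cite{A}. We denote the surface
by $\Sigma$ and the compact domain by $D$. The outer normal of $\Sigma$ is
$\nu=\gamma_v'(T)$. Increasing $T$ replaces $D$ by its metric neighborhood. So we can fix
$T$ such that $\gamma_v(t)$ lies in the interior of $D$ whenever $t_1(v)\le t<T$.

For $z$ in the interior of $D$ we consider the smooth function on $L$
$$F_z(v)=T-\dist(z,y(v)).$$
A point $v$ is critical for $F_z$ if and only if $z=\gamma_v(t)$ for some $t<T$, and then
$F_z(v)=t$. By the Morse index theorem, $v$ is a nondegenerate maximum if $t>t_2(v)$, a
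nondegenerate saddle if $t_1(v)<t<t_2(v)$, and a nondegenerate minimum if $t<t_1(v)$.

A nondegenerate critical point persists under small changes of $z$. Its critical value
$c(z)$ is the $t$-component of a local inverse of the map $(v,t)\mapsto\gamma_v(t)$, and
the level sets of $c$ are pieces of wave fronts. Thus
\begin{equation}\label{hess}
\nabla c=\gamma_v'(t),\qquad
\Hess c=r(t)^{-1}\ \text{ on }\gamma_v'(t)^\perp,\qquad\Hess c\,(\nabla c,\cdot)=0.
\end{equation}

A small $\Ci$ perturbation of $\Sigma$ gives a new sphere $L$ with all the properties
above, and it changes $\int_L\kappa_*$ only slightly. So we may assume that $\Sigma$ is
generic. The function $\dist(z,\cdot)$ has no critical points near $\Sigma$, and hence any
multijet of $F_z$ can be varied freely by perturbing the embedding. The multijet
transversality theorem (see \cite{W}) therefore gives the standard description of a
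generic three-parameter family of functions on a surface. All critical points have finite
multiplicity, so their number is locally bounded in $z$. Outside a relatively closed set
$\mathcal N$, which is a countable union of submanifolds of dimension at most one, each
$z$ is of one of the following types:
\begin{itemize}
\item[(0)] $F_z$ is a Morse function with distinct critical values;
\item[(1)] $F_z$ is a Morse function, and exactly two of its critical values coincide;
\item[(2)] the critical values are distinct, and exactly one critical point is degenerate,
being a birth--death point.
\end{itemize}
The points of type (0) form an open set of full measure. Those of types (1) and (2) form
smooth surfaces.
\vskip.1cm

{\it Step 2. The function $\tau$.}
Let $v$ be a nondegenerate saddle of $F_z$ with value $t$. Near $v$ the set $\{F_z>t\}$
consists of two sectors. We call the saddle {\em merging} if these sectors lie in different
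connected components of $\{F_z>t\}$.

Let $t_1(v)<t<t'<t_2(v)$, and put $z=\gamma_v(t)$ and $z'=\gamma_v(t')$. We claim that if
$v$ is merging for $F_z$, then it is merging for $F_{z'}$. Indeed, by the triangle
inequality
$$F_{z'}-t'\le F_z-t\quad\text{on }L,$$
with equality at $v$. Hence $\{F_{z'}>t'\}\subset\{F_z>t\}$, and
$\Hess F_{z'}\le\Hess F_z$ at $v$. A vector $\xi$ with $\Hess F_{z'}(\xi,\xi)>0$ and its
negative point into the two sectors for both functions. If these sectors are not
connected in the larger set, they are not connected in the smaller one.

It follows that there is $\tau(v)\in[t_1(v),t_2(v)]$ such that $v$ is a merging saddle of
$F_{\gamma_v(t)}$ for $\tau(v)<t<t_2(v)$, and a non-merging saddle for $t_1(v)<t<\tau(v)$.
Being merging is a locally constant property over points of type (0). Hence the set
$$\Omega=\{(v,t):\ \tau(v)<t<T\}$$
is open up to a null set, and $\tau$ is measurable. For almost every $z\in D$, the
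preimages of $z$ in $\Omega$ under $(v,t)\mapsto\gamma_v(t)$ are exactly the maxima and
the merging saddles of $F_z$.
\vskip.1cm

{\it Step 3. A vector field and its divergence.}
At points $z$ of type (0) we define
$$V(z)=\sum_{\text{maxima}}\nabla c\ -\sum_{\text{merging saddles}}\nabla c.$$
For $z$ close to $\Sigma$, the only critical point with $t\ge t_1$ is the one given by the
nearest point of $\Sigma$. So $V$ extends smoothly to a collar of $\Sigma$, and $V=\nu$ on
$\Sigma$. Since the number of critical points is bounded outside this collar, $V$ is
bounded on $D$.

Let $G=\mathrm{Ric}-\frac12\mathrm{Scal}\cdot\Id$ be the Einstein tensor of $X$. It is
divergence free. In dimension three, for every unit vector $a$, the number
$\langle Ga,a\rangle$ is minus the sectional curvature of the plane $a^\perp$. Thus $G$ is
positive definite.

Let $\mathfrak d$ denote the pointwise divergence of $GV$ on the set of points of type
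(0). It is a signed sum of terms $\dv(G\nabla c)=\tr(G\Hess c)$. Let $a_1,a_2$ be
orthonormal eigenvectors of $r(t)$ with eigenvalues $\rho_1,\rho_2$. Then
$\langle Ga_1,a_1\rangle=-\langle Ra_2,a_2\rangle$, and symmetrically, so \eqref{hess} gives
$$\dv(G\nabla c)=-\frac{\langle Ra_2,a_2\rangle}{\rho_1}
-\frac{\langle Ra_1,a_1\rangle}{\rho_2}=-\frac{\tr(Rr)}{\det r}.$$
On the other hand, $J''=-RrJ'$ gives $\partial_t\kappa_t=-\tr(Rr)\,\kappa_t$. The map
$(v,t)\mapsto\gamma_v(t)$ pulls the volume of $X$ back to $|\det r|\,\kappa_t\,dt$. Finally,
$\det r$ is positive at maxima and negative at saddles, which agrees with the signs in the
definition of $V$. The area formula now shows that $\mathfrak d$ is integrable and that
\begin{equation}\label{area}
\int_D\mathfrak d=\int_\Omega\partial_t\kappa_t\,dt=\int_L\kappa_T-\int_L\kappa_\tau.
\end{equation}

{\it Step 4. The jumps of $V$.}
We examine $V$ near a point of type (1) or (2). A nondegenerate critical point whose value
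is not shared with another critical point keeps its status nearby, since the corresponding
superlevel sets change by an isotopy. So only the exceptional critical points matter.

At a point of type (2), a pair of critical points is born on one side of the surface. If it
consists of a maximum and a saddle, then one sector of the saddle lies in the small
component containing the new maximum, and the other does not. The saddle is merging, and
the pair contributes to $V$ the difference of two unit vectors which tends to zero at the
surface. If the pair consists of a saddle and a minimum, then the two sectors of the saddle
are connected around the minimum, and the pair contributes nothing. In both cases $V$ is
continuous across the surface.

At a point of type (1), two critical values $c$ and $c'$ cross. The gradients $\nabla c$ and
$\nabla c'$ are different, as they are the velocities at the same time of two different
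geodesics $\gamma_v$. Fix a regular level slightly above the common value. A saddle at the
common value joins two components of the corresponding superlevel set, or joins a component
to itself. The order of $c$ and $c'$ affects which points are merging only when both are
saddles which join the same two distinct components. In that case the higher one is
merging and the lower one is not. Then, near the surface,
$$V=V_0-\nabla\max(c,c')$$
with $V_0$ smooth. Let $n$ be the unit vector in the direction of $\nabla c'-\nabla c$. It is
normal to the surface, and the jump of $\langle GV,n\rangle$ in the direction of $n$ equals
$$-|\nabla c'-\nabla c|\,\langle Gn,n\rangle<0.$$
In all other cases $V$ is smooth across the surface.

Thus, away from $\mathcal N$, the distributional divergence of $GV$ is at most
$\mathfrak d$. The part of $\mathcal N$ outside the collar is compact and has zero
two-dimensional Hausdorff measure. So there are smooth functions $0\le\zeta_j\le1$ which
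vanish near this set, equal one near $\Sigma$, tend to one almost everywhere, and satisfy
$\int_D|\nabla\zeta_j|\to0$. We apply the divergence theorem to $\zeta_jGV$ and pass to the
limit, using that $V$ is bounded. This gives
\begin{equation}\label{flux}
\int_\Sigma\langle G\nu,\nu\rangle\,dA\le\int_D\mathfrak d.
\end{equation}

{\it Step 5. Conclusion.}
By the Gauss equation, the intrinsic curvature of $\Sigma$ is
$\det r(T)^{-1}-\langle G\nu,\nu\rangle$. The Gauss--Bonnet theorem for the sphere $\Sigma$
yields
$$\int_\Sigma\langle G\nu,\nu\rangle\,dA=\int_L\kappa_T-4\pi.$$
Together with \eqref{area} and \eqref{flux} this gives $\int_L\kappa_\tau\le4\pi$. Since
$\kappa_*\le\kappa_\tau$, the proposition follows.
\end{proof}

\subsection{Construction of the isometry}

Let $h$ be as in Theorem \ref{Main}. By Theorem \ref{Smooth}, its derivative gives
symplectic isomorphisms $Dh:\J_u\to\J_{hu}$ which commute with the shift of time. They
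preserve stable and unstable fields, and so they preserve $Q$. Therefore the image
$\Lambda(u)$ of the vertical plane at $u\in SM_1$ is admissible. We denote its focal times by
$t_1(u)\le t_2(u)$ and consider the continuous function
$$\Psi=t_1+t_2\quad\text{on }SM_1.$$

Let $J_1,J_2$ be a focal basis of $\Lambda(u)$. We write $J_i=Dh(Y_i)$, where $Y_i(0)=0$,
and put
$$w_i=Y_i'(0)\in u^\perp,\qquad a(u)=|w_1|^2+|w_2|^2.$$
The function $a$ does not depend on the choice of the focal basis, and it is measurable,
positive and bounded.

\begin{lemma}\label{derivative}
For every $u\in SM_1$ we have $\frac{d}{ds}\big|_{s=0}\Psi(\f_1^su)=a(u)-2$.
\end{lemma}

\begin{proof}
The plane $\Lambda_s=Dh\{Y\in\J_u:\ Y(s)=0\}$ is $\Lambda(\f_1^su)$ with time shifted by $s$,
so its focal times are $t_i(\f_1^su)+s$. Let $r_s(t)$ be the operator associated with
$\Lambda_s$. It is smooth in $(s,t)$.

Take a smooth family $Y_s\in\J_u$ with $Y_s(s)=0$, and let $J_s=Dh(Y_s)$. A dot will denote
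the derivative in $s$. Evaluating $\omega$ at time $s$, where $\dot Y_s=-Y_s'$, we get
$\omega(\dot Y_s,Y_s)=|Y_s'(s)|^2$. Evaluating it at time $t$ and using $J_s=r_sJ_s'$, we get
$\omega(\dot J_s,J_s)=-\langle\dot r_sJ_s',J_s'\rangle$. Since $Dh$ is symplectic,
\begin{equation}\label{rdot}
\langle\dot r_s(t)J_s'(t),J_s'(t)\rangle=-|Y_s'(s)|^2.
\end{equation}

By \eqref{riccati}, the quadratic form $\partial_tr_0$ is the identity on the kernel of $r_0$.
If $t_1<t_2$, then the kernel at $t_i$ is spanned by the unit vector $J_i'(t_i)$. The implicit
function theorem and \eqref{rdot} show that the $i$-th focal time of $\Lambda_s$ has derivative
$|w_i|^2$ at $s=0$. If $t_1=t_2$, then
$$r_s(t)=(t-t_1)\Id+s\,\dot r_0(t_1)+O\big(s^2+(t-t_1)^2\big).$$
In this case the sum of the focal times has derivative $-\tr\dot r_0(t_1)$, which by
\eqref{rdot} is again $|w_1|^2+|w_2|^2$.
\end{proof}

Let $m$ be the normalized Liouville measure on $SM_1$. The function $\Psi$ has a bounded
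derivative along the flow, and $m$ is invariant. Hence
\begin{equation}\label{mean}
\int a\,dm=2.
\end{equation}

For $x\in M_1$ the sphere $h(S_xM_1)$ is Legendrian, with tangent planes $\Lambda(u)$. Being
simply connected, it lifts to the unit tangent bundle of the universal cover of $M_2$, so
Proposition \ref{total} applies to it. The pullback of $\kappa_*$ by $h$ is the round area
element of $S_xM_1$ multiplied by the function
$$\mu(u)=\frac{\kappa_*(J_1,J_2)}{|w_1\wedge w_2|}.$$
The round sphere has area $4\pi$. Thus the average of $\mu$ over each fiber is at most one,
and so $\int\mu\,dm\le1$. We now use the inequality $|w_1\wedge w_2|\le a/2$, Lemma
\ref{basis}, and Jensen's inequality with \eqref{mean}:
$$1\ \ge\ \int\mu\,dm\ \ge\ \int\frac{2\,\kappa_*(J_1,J_2)}{a}\,dm\ \ge\
\int\frac2a\,dm\ \ge\ 1.$$

All these inequalities are therefore equalities. By Lemma \ref{basis}, $t_1=t_2$ almost
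everywhere, and by continuity everywhere. Equality in Jensen's inequality gives $a=2$ almost
everywhere. By Lemma \ref{derivative} the continuous function $\Psi$ is invariant under the
flow, so it is constant by transitivity. Hence $t_1=t_2=-t_0$ for a constant $t_0$, which
means that
$$\Lambda(u)=\{J\in\J_{hu}:\ J(-t_0)=0\}\qquad\text{for all }u\in SM_1.$$

It follows that the conjugacy $h_0=\f_2^{-t_0}\circ h$ maps vertical planes to vertical planes.
So it maps the fibers of $SM_1\to M_1$ onto the fibers of $SM_2\to M_2$, and it covers a
diffeomorphism $\psi:M_1\to M_2$. Since $h_0$ commutes with the flows,
$\psi(\gamma_u(t))=\gamma_{h_0u}(t)$. Differentiating at $t=0$ we obtain $D\psi(u)=h_0(u)$ for
every unit vector $u$. Thus $\psi$ is an isometry and $h=\f_2^{t_0}\circ D\psi$.
This proves Theorem \ref{Main}. \hfill$\square$

\end{document}
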